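\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\H{\mathbb{H}}
\def\SL{{\rm SL}}
\def\ep{\epsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1 & #2 \\ #3 & #4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Beyond the Goldfeld--Sarnak bound]{Sums of Kloosterman sums beyond the Goldfeld--Sarnak bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1983 Goldfeld and Sarnak proved an asymptotic formula for sums of the Kloosterman sums attached to a multiplier system of real weight on a finite-index subgroup of $\SL_2(\Z)$. For noncongruence subgroups and multipliers no analogue of the Weil bound is available, and their error term is $O(x^{1/3+\ep})$. We lower the exponent to $3/10$ for every subgroup, weight and multiplier. As a consequence, Petersson's exact formula holds with a convergent series in all weights $k>13/10$, and Dedekind sums are equidistributed modulo one when their denominators lie in an interval of length $x^{3/10+\ep}$. The proof detects cancellation in intervals which are too short for the spectral estimate. It rests on a bound for bilinear forms over pairs of lattice points whose inner product lies in a short interval.
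\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction}

Rademacher's series \cite{Rademacher} for the partition function expresses the coefficients of a modular form in terms of Bessel functions and the Kloosterman sums $A_c(n)$ of the eta function. Series of this kind can be written down in every real weight $k$. They converge absolutely when $k<0$ or $k>2$, but for the remaining weights their convergence depends on cancellation among the Kloosterman sums. Ahlgren and Andersen \cite{AA} met this difficulty in weight $3/2$ when they proved the formula
\[
\spt(n)=\frac\pi6(24n-1)^{\frac14}\sum_{c=1}^\infty\frac{A_c(n)}{c}\left(I_{1/2}-I_{3/2}\right)\left(\frac{\pi\sqrt{24n-1}}{6c}\right)
\]
for the smallest parts function. They resolved it with a general theorem of Goldfeld and Sarnak \cite{GS}. The purpose of this paper is to strengthen that theorem.

Let $\Gamma\ni -I$ be a subgroup of finite index in $\SL_2(\Z)$, and let $\chi$ be a multiplier system of weight $k\in\R$ on $\Gamma$. Write $e(t):=e^{2\pi it}$. Let $q$ be the width of the cusp $\infty$, write $\chi\left(\mat1q01\right)=e(-\kappa)$ with $0\leq\kappa<1$, and put $\widetilde n:=(n-\kappa)/q$ for $n\in\Z$. The Kloosterman sums of $\chi$ and their summatory function are
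\begin{equation}\label{eq:def-S}
S(m,n,c,\chi):=\sum_{\substack{\gamma=\mat abcd\in\Gamma\\ 0\leq a,d<qc}}\overline{\chi(\gamma)}\,e\left(\frac{\widetilde ma+\widetilde nd}{c}\right),
\qquad
{\bf S}(x):=\sum_{1\leq c\leq x}\frac{S(m,n,c,\chi)}{c}.
\end{equation}
Goldfeld and Sarnak showed that if $S(m,n,c,\chi)\ll c^{\beta+\ep}$, then
\begin{equation}\label{eq:GS}
{\bf S}(x)=\sum_{j}\tau_j\,\frac{x^{2s_j-1}}{2s_j-1}+O\left(x^{\frac\beta3+\ep}\right).
\end{equation}
The finitely many numbers $s_j\in(\frac12,1)$ come from the exceptional eigenvalues of the Laplacian. They and the coefficients $\tau_j$ are defined in Section~\ref{sec:zeta}.

For the classical Kloosterman sums, Weil's bound gives $\beta=\frac12$, and \eqref{eq:GS} recovers Kuznetsov's exponent $\frac16$ \cite{Kuznetsov} (see \cite{Sono} for a recent logarithmic improvement). The same value of $\beta$ is admissible for the multipliers of the eta and theta functions. In these and related cases there has been much work on the dependence on $m$ and $n$ (see, e.g., \cite{AA2,AAW,Sun}). For a noncongruence subgroup, or for a general real weight, the only available value is the trivial one, $\beta=1$. To our knowledge the resulting exponent $\frac13$ has not been improved. We prove the following.

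\begin{theorem}\label{thm:main}
Let $\Gamma$, $k$ and $\chi$ be arbitrary as above, and suppose that $m>0$ and $\widetilde n\neq0$. Then for every $\ep>0$ we have
\[
\sum_{c\leq x}\frac{S(m,n,c,\chi)}{c}=\sum_{j}\tau_j\,\frac{x^{2s_j-1}}{2s_j-1}+O\left(x^{\frac3{10}+\ep}\right).
\]
The implied constant may depend on $\Gamma$, $k$, $\chi$, $m$, $n$ and $\ep$.
\end{theorem}

This is what \eqref{eq:GS} would give if one could take $\beta=\frac9{10}$. That bound for the individual sums is false for some multipliers (see the remark in Section~\ref{sec:eta}), so Theorem~\ref{thm:main} cannot be reached by way of \eqref{eq:GS}. The theorem does not improve the exponent $\frac16$ in the cases where the Weil bound holds, and it falls well short of the error term $O(x^\ep)$ which Linnik and Selberg \cite{Selberg} predicted for the classical sums.

Our first application is to exact formulas. In weights $0<k<2$ such formulas were studied by Pribitkin \cite{Pribitkin:small} by means of analytic continuation. For a general multiplier, the estimate \eqref{eq:GS} proves the convergence of Petersson's series only when $k>\frac43$.

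\begin{theorem}\label{thm:petersson}
Suppose that $\frac{13}{10}<k<2$ and that $m,n>0$. Let $f=\sum a_f(n)e(\widetilde n\tau)$ run over an orthonormal basis of the cusp forms of weight $k$ and multiplier $\chi$ on $\Gamma$. Then
\[
\frac{q\,\Gamma(k-1)}{\big(4\pi\sqrt{\widetilde m\widetilde n}\big)^{k-1}}\sum_f\overline{a_f(m)}\,a_f(n)
=\delta_{m,n}+\frac{2\pi i^{-k}}{q}\sum_{c=1}^\infty\frac{S(m,n,c,\chi)}{c}J_{k-1}\left(\frac{4\pi\sqrt{\widetilde m\widetilde n}}{c}\right),
\]
and the series on the right converges.
\end{theorem}

Here the norm is $\|f\|^2=\int_{\Gamma\backslash\H}|f(\tau)|^2(\im\tau)^k\,d\mu(\tau)$, with $\mu$ the hyperbolic area.

\begin{example}
Let $s(d,c)$ be the Dedekind sum, and define $p_k(n)$ and $A_{c,k}(n)$ by
\[
\prod_{j\geq1}(1-z^j)^{2k}=\sum_{n\geq0}p_k(n)z^n,\qquad
A_{c,k}(n):=\sum_{\substack{d\bmod c\\(d,c)=1}}e\left(k\,s(d,c)+\frac{nd}c\right).
\]
For $\frac{13}{10}<k<2$ and $n\geq1$, Theorem~\ref{thm:petersson} gives
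\begin{equation}\label{eq:example}
p_k(n)=\frac{2\pi\|\eta^{2k}\|^2}{\Gamma(k-1)}\,\mu_n^{k-1}\sum_{c=1}^\infty\frac{A_{c,k}(n)}{c}J_{k-1}\left(\frac{\mu_n}{c}\right),
\qquad \mu_n:=\frac\pi3\sqrt{k(12n+k)}.
\end{equation}
The new range of weights includes the form $\eta^{8/3}$.
\end{example}

Our second application is to the Dedekind sums themselves. Vardi \cite{Vardi} deduced from \eqref{eq:GS} that the numbers $r\,s(d,c)$ with $c\leq x$ are equidistributed modulo one (see \cite{Burrin} for other Fuchsian groups). His argument applies to denominators in intervals of length $x^{1/3+\ep}$. Theorem~\ref{thm:main} allows shorter intervals.

\begin{theorem}\label{thm:dedekind}
Fix a real number $r\neq0$ and fix $\ep>0$. Suppose that $x^{\frac3{10}+\ep}\leq H\leq x$. As $x\to\infty$, the numbers
\[
r\,s(d,c)\qquad\text{with}\qquad x<c\leq x+H,\quad 0<d<c,\quad (d,c)=1
\]
become equidistributed modulo one.
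\end{theorem}

The exponent $\frac13$ arises as follows. Apart from main terms, a smooth sum of $S(m,n,c,\chi)/c$ over an interval of length $H$ near $x$ is $O(x^\ep(x/H)^{1/2})$ by spectral theory, and it is trivially $O(H)$. These bounds meet at $H=x^{1/3}$, and we must beat both of them there. To do so we cut the continued fraction of $a/c$ into two pieces. This writes $c$ as an inner product $u\cdot v$ of vectors in $\Z^2$, and the multiplier becomes a bilinear expression in $u$ and $v$. The decomposition goes back to Heilbronn \cite{Heilbronn}. It was used to create bilinear forms by Bourgain and Kontorovich \cite{BK}, and cuts of the same kind appear in the recent work of Kim and Lee \cite{KL}.

A mean value estimate of the strength of the double large sieve \cite{BI} bounds our bilinear form by exactly the spectral bound. We gain by making the cut far from the middle. After Cauchy's inequality and Poisson summation in the long variable $u$, the kernel which remains is a short sum of explicit oscillating functions of the short variables. These can be treated by a second application of Cauchy's inequality, in the spirit of van der Corput and of Fouvry and Iwaniec \cite{FI}. The key fact in this step is that a certain Jacobian is a definite quadratic form (Lemma~\ref{lem:phase}).

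\section{Preliminaries}

We collect the facts which we need about multipliers, continued fractions and the Kloosterman zeta function. Throughout, $x$ is large and $\Gamma$, $k$, $\chi$, $m$, $n$ are fixed. Implied constants may depend on these, on $\ep$, and on fixed smooth functions. We abbreviate $S(c):=S(m,n,c,\chi)$, so that $|S(c)|\leq q^2c$. A quantity is \emph{negligible} if it is $O(x^{-A})$ for every $A$. We write $\widehat G(\xi):=\int G(t)e(-t\xi)\,dt$, and $\|t\|$ denotes the distance from a real number $t$ to $\Z$. For $u,v\in\R^2$ we put $[u,v]:=u_1v_2-u_2v_1$.

\subsection{Multiplier systems}
For $A=\mat abcd$ let $j(A,\tau):=c\tau+d$, with argument in $(-\pi,\pi]$. The number
\[
\omega(A,B):=j(A,B\tau)^k\,j(B,\tau)^k\,j(AB,\tau)^{-k}
\]
has modulus one and is independent of $\tau\in\H$. It satisfies
\begin{equation}\label{eq:cocycle}
\omega(A,BC)\,\omega(B,C)=\omega(AB,C)\,\omega(A,B).
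\end{equation}
A multiplier system is a function $\chi$ on $\Gamma$ of modulus one with $\chi(-I)=e^{-\pi ik}$ and $\chi(AB)=\omega(A,B)\chi(A)\chi(B)$. We extend $\chi$ by zero to $\SL_2(\Z)$.

\begin{lemma}\label{lem:factor}
There are functions $f_\rho$ and $g_\rho$ on $\SL_2(\Z)$, bounded by $1$ and indexed by $\rho\in\Gamma\backslash\SL_2(\Z)$, such that
\[
\chi(\gamma_1\gamma_2)=\sum_\rho f_\rho(\gamma_1)\,g_\rho(\gamma_2)
\]
whenever $\gamma_1,\gamma_2\in\SL_2(\Z)$ have non-negative entries.
\end{lemma}

\begin{proof}
The three values of $j$ in the definition of $\omega(\gamma_1,\gamma_2)$ have arguments in $[0,\pi)$, so $\omega(\gamma_1,\gamma_2)=1$. Fix coset representatives $\rho$, and set
\[
f_\rho(\gamma):=\chi(\gamma\rho^{-1})\,\omega(\gamma\rho^{-1},\rho),\qquad
g_\rho(\gamma):=\chi(\rho\gamma)\,\overline{\omega(\rho,\gamma)}.
\]
Exactly one $\rho$ has $A:=\gamma_1\rho^{-1}\in\Gamma$. For this $\rho$ we have $\chi(\gamma_1\gamma_2)=\omega(A,\rho\gamma_2)\chi(A)\chi(\rho\gamma_2)$, which equals $f_\rho(\gamma_1)g_\rho(\gamma_2)$ by \eqref{eq:cocycle}.
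\end{proof}

\subsection{Continued fractions}\label{sec:cf}
Let $X:=\mat1101$ and $Y:=\mat1011$. The matrices $\mat abcd\in\SL_2(\Z)$ with $c\geq2$ and $0\leq a,d<qc$ are given, each exactly once, by $X^i\gamma X^{i'}$, where $0\leq i,i'<q$ and $\gamma$ is such a matrix with $0<a,d<c$. Each $\gamma$ of the latter kind is uniquely of the form
\begin{equation}\label{eq:word}
\gamma=Y^{a_1}X^{a_2}Y^{a_3}\cdots Y^{a_\ell},\qquad \ell\text{ odd},\quad a_1,\dots,a_\ell\geq1,
\end{equation}
and every such word other than $Y$ occurs. If $K$ denotes the continuant, then
\[
c=K(a_1,\dots,a_\ell),\qquad \frac ac=[0;a_1,\dots,a_\ell],\qquad \frac dc=[0;a_\ell,\dots,a_1].
\]

Suppose that $1\leq j<\ell$. We cut the word into the \emph{head} $(a_1,\dots,a_j)$ and the \emph{tail} $(a_{j+1},\dots,a_\ell)$, and we define
\[
u:=\big(K(a_1,\dots,a_j),\,K(a_1,\dots,a_{j-1})\big),\qquad
v:=\big(K(a_{j+1},\dots,a_\ell),\,K(a_{j+2},\dots,a_\ell)\big).
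\]
These vectors are primitive, with $1\leq u_2\leq u_1$ and $1\leq v_2\leq v_1/a_{j+1}$, and we have
\begin{equation}\label{eq:inner}
c=u\cdot v.
\end{equation}
A rational number has at most one continued fraction whose length has a given parity. So once the parity of $j$ is fixed, $u$ determines the head and $v$ determines the tail. Finally, we have
\begin{equation}\label{eq:approx}
\frac ac=[0;a_1,\dots,a_j]+O(u_1^{-2}),\qquad \frac dc=[0;a_\ell,\dots,a_{j+1}]+O(v_1^{-2}).
\end{equation}

\subsection{The Kloosterman zeta function}\label{sec:zeta}
For $\tau=t+iy$ let
\[
\Delta_k:=-y^2\left(\frac{\partial^2}{\partial t^2}+\frac{\partial^2}{\partial y^2}\right)+iky\frac{\partial}{\partial t}.
\]
We regard $\Delta_k$ as a self-adjoint operator on the space $L^2(\Gamma\backslash\H,\chi,k)$ of square-integrable functions with automorphy factor $\chi(\gamma)\,j(\gamma,\tau)^k/|j(\gamma,\tau)|^k$. Selberg's zeta function \cite{Selberg} is
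\[
Z(s):=\sum_{c\geq1}\frac{S(c)}{c^{2s}},\qquad \re s>1.
\]
The following is Theorem~1 of \cite{GS} when $n>0$. For $n\leq 0$ see \cite{Pribitkin:zeta} and \cite[Section~6]{AA}.

\begin{proposition}\label{prop:GS}
Suppose that $m>0$ and $\widetilde n\neq0$. Then $Z(s)$ is meromorphic in $\re s>\frac12$. It has finitely many poles there. They are simple, and they lie at points $s_j\in(\frac12,1)$ for which $s_j(1-s_j)$ is an eigenvalue of $\Delta_k$. For $\re s\geq\frac12+\ep$ and $|\im s|\geq1$ we have $Z(s)\ll|s|^{\frac12}$.
\end{proposition}

The coefficients in \eqref{eq:GS} and Theorem~\ref{thm:main} are $\tau_j:=2\Res_{s=s_j}Z(s)$. A formula for them in terms of the Fourier coefficients of eigenfunctions is given in \cite[Section~6]{AA}.

\section{A bilinear form in lattice points}\label{sec:bilinear}

This section contains the main estimate, which involves no automorphic forms. Let $G$ be a fixed Schwartz function for which $\widehat G$ is supported in $\frac12\leq|\xi|\leq2$. Suppose that
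\begin{equation}\label{eq:ranges}
1\leq H\leq x^{\frac25},\qquad H\leq N\leq V\leq x^{\frac12},
\end{equation}
and put
\[
U:=\frac xV,\qquad T:=\frac xH,\qquad g(t):=G\left(\frac{t-x}{H}\right).
\]

\begin{proposition}\label{prop:bilinear}
Let $\alpha_u$ and $\beta_v$ be complex numbers of modulus at most $1$. Suppose that $\alpha$ is supported on $\Z^2\cap[0,U]^2$ and that $\beta$ is supported on the primitive vectors in $[V/4,4V]\times[0,8N]$. Then
\[
\Big|\sum_{u,v}\alpha_u\beta_v\,g(u\cdot v)\Big|^2\ll x^{2+\ep}\left(\frac{U^2}{T}+NT^{\frac13}+N^{\frac32}\right).
\]
\end{proposition}

After splitting $G$ into two parts and conjugating one of them, we may assume that $\widehat G$ is supported in $[\frac12,2]$. Fix a smooth compactly supported function $W\geq0$ on $\R^2$ with $W\geq1$ on $[0,1]^2$. For a positive integer $Q$ define
\[
\mathcal M_Q:=\sum_{u\in Q^{-1}\Z^2}W\left(\frac uU\right)\Big|\sum_v\beta_v\,g(u\cdot v)\Big|^2 .
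\]
By Cauchy's inequality and positivity we have
\begin{equation}\label{eq:cauchy}
\Big|\sum_{u,v}\alpha_u\beta_v\,g(u\cdot v)\Big|^2\ll U^2\mathcal M_1\leq U^2\mathcal M_Q.
\end{equation}

\subsection{Poisson summation}
Given $w\in\R^2$ and linearly independent vectors $v,v'\in\R^2$, we write
\[
p:=[v,v'],\qquad y:=[w,v],\qquad y':=[w,v'],
\]
so that
\begin{equation}\label{eq:w}
w=\frac{y'}{p}\,v-\frac{y}{p}\,v'.
\end{equation}
Let $u^*$ be the vector with $u^*\cdot v=u^*\cdot v'=x$, and define
\[
A_w(v,v'):=\frac{H^2}{|p|}\,W\left(\frac{u^*}{U}\right)\widehat G\left(\frac{Hy'}{p}\right)\overline{\widehat G\left(\frac{Hy}{p}\right)},
\qquad
\Phi_w(v,v'):=x\,\frac{y-y'}{p}.
\]
Note that distinct vectors in the support of $\beta$ are linearly independent.

\begin{lemma}\label{lem:poisson}
For $1\leq Q\leq x$ we have
\[
\mathcal M_Q=Q^2\sum_{w\in Q\Z^2}\ \sum_{v\neq v'}\beta_v\overline{\beta_{v'}}\,A_w(v,v')\,e\big(\Phi_w(v,v')\big)+O\left(\frac{Q^2U^2VN}{T}\right).
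\]
\end{lemma}

\begin{proof}
Let $v$ be in the support of $\beta$. Since $v$ is primitive and $U\geq V$, each element of $Q^{-1}\Z$ equals $u\cdot v$ for $O(QU/V)$ points $u\in Q^{-1}\Z^2$ with $|u|\ll U$. There are $O(VN)$ vectors $v$, so
\begin{equation}\label{eq:diag}
\sum_v|\beta_v|\sum_{\substack{u\in Q^{-1}\Z^2\\|u|\ll U}}|g(u\cdot v)|\ll VN\cdot QH\cdot\frac{QU}{V}=\frac{Q^2U^2VN}{T}.
\end{equation}
We expand the square in $\mathcal M_Q$. The terms with $v=v'$ are bounded by \eqref{eq:diag}.

In the terms with $v\neq v'$ we replace $W(u/U)$ by $W(u^*/U)$. To estimate the error, let $H_1:=Hx^{1/100}$. By the rapid decay of $G$ we need only consider those $u$ for which $u\cdot v$ and $u\cdot v'$ are both within $H_1$ of $x$. The identity $|p||u|=|(u\cdot v)v'-(u\cdot v')v|$ gives
\begin{equation}\label{eq:ustar}
|p||u^*|=x|v-v'|,\qquad |p||u-u^*|\ll H_1V=o(x).
\end{equation}
So if either of the two weights is non-zero, then $|u|,|u^*|\ll U$ and $|u-u^*|\ll H_1/|v-v'|$. It follows that
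\[
W(u/U)-W(u^*/U)\ll\frac{H_1}{U|v-v'|}\leq\frac{x^{-9/100}}{|v-v'|}.
\]
We also have $|u|\gg U$ and $|u\cdot(v-v')|\leq2H_1$. Thus, for fixed $u$ and $v$, the point $v'$ lies within $o(1)$ of a fixed line through $v$, and $\sum_{v'}|v-v'|^{-1}\ll\log x$. The total error is therefore bounded by \eqref{eq:diag} as well.

It remains to apply Poisson summation to the function $u\mapsto g(u\cdot v)\overline{g(u\cdot v')}$. By \eqref{eq:w}, its Fourier transform at $w$ is $|p|^{-1}\,\widehat g(y'/p)\,\overline{\widehat g(y/p)}$. Since $\widehat g(\theta)=He(-x\theta)\widehat G(H\theta)$, the lemma follows.
\end{proof}

By \eqref{eq:w}, only those $w$ with $0<|w|\ll V/H$ contribute to the sum in Lemma~\ref{lem:poisson}. So for a suitable $Q\asymp V/H$ that sum is empty, and we obtain
\begin{equation}\label{eq:sieve}
\mathcal M_1\leq\mathcal M_Q\ll TVN.
\end{equation}
This is the mean value estimate mentioned in the introduction. To improve on it we take $Q=1$ and use the oscillation of $\Phi_w$.

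\subsection{The phase}
Choose a smooth function $\psi$ supported in $[\frac12,2]$ with $\sum_D\psi(t/D)=1$ for $t\geq1$, where $D$ runs over $1,2,4,\dots$. Define
\[
B_{w,D}:=\sum_{v\neq v'}\beta_v\overline{\beta_{v'}}\,A_{w,D}(v,v')\,e\big(\Phi_w(v,v')\big),\qquad
A_{w,D}(v,v'):=A_w(v,v')\,\psi\left(\frac{|v-v'|}{D}\right).
\]
In a non-zero term we have $|p|\gg VD$ by the first formula in \eqref{eq:ustar}, while $|p|\ll VN$. So we may suppose that $D\ll N$. Put
\[
F:=\frac{TD}{V},\qquad \delta:=DF^{-\frac13}.
\]
By \eqref{eq:ranges} we have $F\geq x^{1/10}$, so that $\delta\leq Dx^{-1/30}$.

For a large constant $C$, let $\Omega$ be the set of pairs $(v,v')\in\R^2\times\R^2$ with
\begin{gather*}
C^{-1}V\leq v_1,v_1'\leq CV,\qquad |v_2|,|v_2'|\leq CN,\qquad |v-v'|\leq CD,\\
|p|\geq C^{-1}VD,\qquad C^{-1}\leq\frac{Hy}{p},\,\frac{Hy'}{p}\leq C.
\end{gather*}
On $\Omega$ we have
\begin{equation}\label{eq:sizes}
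|v-v'|\asymp D,\qquad |p|\asymp VD,\qquad |y|\asymp|y'|\asymp\frac{VD}{H},\qquad yy'>0,\qquad |w|\ll\frac VH.
\end{equation}
Moving $v$ and $v'$ by $O(\delta)$ changes $p$, $y$ and $y'$ by factors $1+o(1)$. We can therefore fix $C$ so that $\Omega$ contains every point within $10\delta$ of a pair which contributes to $B_{w,D}$.

Let $\Theta(v,v')$ be the $2\times2$ matrix $\big(\partial^2\Phi_w/\partial v_i\partial v_j'\big)$. We write $\partial^j$ for any partial derivative of order $j$ in the coordinates of $(v,v')$.

\begin{lemma}\label{lem:phase}
On $\Omega$ the following hold.
\begin{enumerate}
\item We have $\partial^jA_{w,D}\ll\dfrac{H^2}{VD}\,D^{-j}$ for $j\geq0$, and $\partial^j\Phi_w\ll FD^{-j}$ for $j\geq1$.
\item Fix $v'$ and a non-zero $h\in\R^2$, and let $\Lambda:=F|h|/D^2$. The map $v\mapsto\Theta(v,v')h$ is at most nine-to-one, its values are $O(\Lambda)$, and its Jacobian $J$ satisfies $|J|\gg\Lambda^2/V^2$.
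\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:sizes}, each of the functions $f=p,\ y,\ y',\ |v-v'|$ satisfies $\partial^jf\ll|f|D^{-j}$. The vector $u^*/U$ is a rotation of $V(v-v')/p$ through a right angle. These facts give the bound for $A_{w,D}$.

For the phase, fix a point of $\Omega$ and let $\theta\ll1/H$ be the value of $(y-y')/p$ there. Then
\[
\Phi_w-x\theta=\frac{x\,[w+\theta v,\,v-v']}{p}.
\]
At the chosen point, \eqref{eq:w} gives $w+\theta v=(y/p)(v-v')\ll D/H$. So the derivatives of order $j\geq 0$ of the bracket are $O(D^{2-j}/H)$ at that point. Since $xD^2/(HVD)=F$, this proves (1), and with it the bound $\Theta h\ll\Lambda$.

For (2), note that $\Theta h=\nabla_vf$, where $f:=h\cdot\nabla_{v'}\Phi_w$. Put $\lambda:=[w,h]$ and $\mu:=[h,v']$. Then
\begin{equation}\label{eq:h}
y'h=\mu w+\lambda v',
\end{equation}
so that $y'[v,h]=\lambda p-\mu y$ and
\[
f=-x\left(\frac\lambda p+\frac{(y-y')[v,h]}{p^2}\right)=\frac{x}{y'}\,f_0,\qquad
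f_0:=\frac{\mu y(y-y')}{p^2}-\frac{\lambda y}{p}.
\]
The numbers $y'$, $\lambda$ and $\mu$ do not depend on $v$, and $v\mapsto(y,p)$ is a linear map of determinant $-y'$. Hence $J$ is $x^2$ times the Hessian determinant of $f_0$ in the variables $(y,p)$. We have
\[
\frac{\partial^2f_0}{\partial y^2}=\frac{2\mu}{p^2},\qquad
\frac{\partial^2f_0}{\partial y\,\partial p}=\frac{\lambda p-2\mu(2y-y')}{p^3},\qquad
\frac{\partial^2f_0}{\partial p^2}=\frac{6\mu y(y-y')-2\lambda yp}{p^4},
\]
and therefore
\begin{equation}\label{eq:J}
J=-\frac{x^2}{p^6}\Big(\big(2\mu(y-y')-\lambda p\big)^2+4\mu^2yy'\Big).
\end{equation}
By \eqref{eq:sizes}, the product $yy'$ is positive and of size $p^2/H^2$, and $y-y'\ll|p|/H$. So the expression in the outer parentheses is $\gg p^2(\lambda^2+\mu^2/H^2)$. From \eqref{eq:h} and \eqref{eq:sizes} we get $|\lambda|+|\mu|/H\gg|h|D/H$. It follows that
\[
|J|\gg\frac{x^2|h|^2D^2}{H^2p^4}\asymp\frac{T^2|h|^2}{V^4D^2}=\frac{\Lambda^2}{V^2}.
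\]
Finally, after multiplication by $p^3$, an equation $\nabla_vf=\xi$ becomes a pair of polynomial equations of degree at most three. Its solutions in $\Omega$ are non-degenerate because $J\neq0$, so by B\'ezout's theorem there are at most nine of them.
\end{proof}

\subsection{The off-diagonal terms}
For a second large constant $C'$, define
\[
\mathcal Z_{w,D}:=\left\{z\in\R^2\ :\ C^{-1}V\leq z_1\leq CV,\ \ |z_2|\leq CN,\ \ |[w,z]|\leq C'VD/H\right\},
\]
and write $|\mathcal Z_{w,D}|$ for its area. We choose $C'$ so that $v'\in\mathcal Z_{w,D}$ whenever $(v,v')\in\Omega$.

\begin{lemma}\label{lem:block}
We have
\[
B_{w,D}\ll\frac{H^2}{D}\,|\mathcal Z_{w,D}|\left(F^{\frac13}+DF^{-\frac13}\right)\log^2x.
\]
\end{lemma}

\begin{proof}
Suppose first that $\delta<1$, so that $D<F^{1/3}$. If $C$ and $C'$ are large enough, then $v'+[0,1)^2\subset\mathcal Z_{w,D}$ for each $v'$ which contributes. So there are $O(D^2|\mathcal Z_{w,D}|)$ non-zero terms, each of size $O(H^2/(VD))$. This suffices, since $D^2\ll VF^{1/3}$.

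Now suppose that $\delta\geq1$. For $z,z'\in\R^2$, let $B(z,z')$ be the part of $B_{w,D}$ with $v\in z+[0,\delta)^2$ and $v'\in z'+[0,\delta)^2$. Then
\begin{equation}\label{eq:average}
B_{w,D}=\delta^{-4}\iint_\Omega B(z,z')\,dz\,dz'.
\end{equation}
Fix a pair $(z,z')$ with $B(z,z')\neq0$. For $t,t'\in[-2\delta,2\delta]^2$ define $R(t,t')$ by
\[
\Phi_w(z+t,z'+t')=\Phi_w(z+t,z')+\Phi_w(z,z'+t')-\Phi_w(z,z')+t\cdot\Theta(z,z')t'+R(t,t').
\]
The Taylor expansion of $R$ at the origin has no terms of degree less than three, and $F\delta^3=D^3$. So Lemma~\ref{lem:phase} gives $\partial^jR\ll\delta^{-j}$ for all $j\geq0$. We multiply $A_{w,D}\,e(R)$ by a smooth cutoff at scale $\delta$ and apply Fourier inversion. This expresses it, for $t,t'\in[0,\delta)^2$, as a superposition of characters $e(\xi\cdot t+\xi'\cdot t')$ of total mass $O(H^2/(VD))$. Therefore
\[
B(z,z')\ll\frac{H^2}{VD}\,\sup_{|b_t|,|b'_{t'}|\leq1}\Big|\sum_{t,t'}b_tb'_{t'}\,e\big(t\cdot\Theta(z,z')t'\big)\Big|,
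\]
where $t$ and $t'$ run over the points of $[0,\delta)^2$ which lie in $\Z^2-z$ and $\Z^2-z'$ respectively. We apply Cauchy's inequality in $t$ and sum the resulting geometric series. This gives
\begin{equation}\label{eq:local}
B(z,z')\ll\frac{H^2}{VD}\,\delta^2\,\nu(z,z'),\qquad\text{where}\qquad
\nu(z,z')^2:=\sum_{\substack{h\in\Z^2\\|h|\leq2\delta}}E\big(\Theta(z,z')h\big)
\end{equation}
and $E(\xi):=\min(\delta,\|\xi_1\|^{-1})\min(\delta,\|\xi_2\|^{-1})$.

We now fix $z'$ and integrate over those $z$ with $(z,z')\in\Omega$, a set of area $O(D^2)$. The integral of $E$ over a disc of radius $O(\Lambda)$ is $O((1+\Lambda^2)\log^2x)$. So for $h\neq0$, Lemma~\ref{lem:phase} and a change of variables give
\[
\int E\big(\Theta(z,z')h\big)\,dz\ll\frac{V^2}{\Lambda^2}(1+\Lambda^2)\log^2x=V^2\left(1+\frac{D^4}{F^2|h|^2}\right)\log^2x.
\]
The term $h=0$ contributes $O(D^2\delta^2)$. Hence $\int\nu^2\,dz\ll V^2(\delta^2+D^4/F^2)\log^3x$, and so
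\[
\int\nu(z,z')\,dz\ll DV\left(\delta+\frac{D^2}{F}\right)\log^2x.
\]
With \eqref{eq:average} and \eqref{eq:local}, this shows that
\[
B_{w,D}\ll H^2\,|\mathcal Z_{w,D}|\left(\frac1\delta+\frac{D^2}{F\delta^2}\right)\log^2x,
\]
which is the stated bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bilinear}]
We first sum the areas $|\mathcal Z_{w,D}|$ over $w\in\Z^2$ with $0<|w|\ll V/H$. Recall that $D\ll N$. If $\mathcal Z_{w,D}$ is not empty, then $|w_2|V\ll|w_1|N+VD/H$. Since $N\geq H$, there are $O(N/H)$ possibilities for $w_2$. If $w_1\neq0$, then the area is $O(V^2D/(H|w_1|))$. If $w_1=0$, then $0<|w_2|\ll D/H$ and the area is $O(VN)$. Altogether we have
\[
\sum_w|\mathcal Z_{w,D}|\ll\frac{V^2ND}{H^2}\log x.
\]
We apply Lemma~\ref{lem:block} and sum over $D\ll N$. Since $F=TD/V\ll T$, we find that
\[
\sum_{w,D}|B_{w,D}|\ll x^\ep V^2\left(NT^{\frac13}+N^2P^{-\frac13}\right),\qquad\text{where }P:=\frac{TN}{V}.
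\]
Lemma~\ref{lem:poisson} with $Q=1$ now gives
\[
\mathcal M_1\ll x^\ep V^2\left(\frac{U^2}{T}+NT^{\frac13}+N^2P^{-\frac13}\right),
\]
while \eqref{eq:sieve} says that $\mathcal M_1\ll V^2P$. We use the first bound if $P\geq N^{3/2}$ and the second otherwise. Since $UV=x$, the proposition follows from \eqref{eq:cauchy}.
\end{proof}

\section{Kloosterman sums in short intervals}

In this section we deduce from Proposition~\ref{prop:bilinear} an estimate for short sums of Kloosterman sums.

\begin{proposition}\label{prop:short}
Let $G$ be a Schwartz function for which $\widehat G$ is supported in $\frac12\leq|\xi|\leq2$. For $1\leq H\leq x^{2/5}$ we have
\[
\sum_{c\geq1}S(c)\,G\left(\frac{c-x}{H}\right)\ll x^{\frac{23}{18}+\ep}H^{\frac1{18}}.
\]
\end{proposition}

\begin{proof}
Let $g(t):=G((t-x)/H)$, and put
\[
N:=x^{\frac29}H^{\frac49},\qquad M:=\frac xN.
\]
Since $H\leq x^{2/5}$, we have $H\leq N\leq x^{2/5}$. Up to a negligible error we may restrict the sum to $x/2<c\leq2x$. By Section~\ref{sec:cf} it is enough to estimate, for each fixed pair $0\leq i,i'<q$, the sum
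\[
\sum_\gamma\overline{\chi(X^i\gamma X^{i'})}\;e\left(\frac{\widetilde ma+\widetilde nd}{c}\right)g(c),
\]
where $\gamma=\mat abcd$ runs over the words \eqref{eq:word} with $x/2<c\leq2x$. For such a word let $K_j:=K(a_1,\dots,a_j)$, with $K_0=1$. There is a unique index $0\leq j<\ell$ with
\begin{equation}\label{eq:cut}
K_j\leq M<K_{j+1}.
\end{equation}

The words with $K_j\leq Mx^{-1/10}$ can be treated trivially. For these we have $0<\|K_ja/c\|<1/M$, because $K_j<c$ is the denominator of a convergent to $a/c$. For given integers $c$ and $t$, at most $2c/M$ residues $a\bmod c$ satisfy $0<\|ta/c\|<1/M$. So there are $O(x^{9/10})$ such words for each $c$, and their total contribution is $O(x^{9/10}H)$. This is $O(x^{23/18}H^{1/18})$, since $H\leq x^{2/5}$.

The remaining words are covered by the disjoint ranges
\[
U/2<K_j\leq U,\qquad U=M/L,\qquad L=1,2,4,\dots,\quad L\leq x^{\frac1{10}}.
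\]
Fix one of these ranges, fix the parity of $j$, and let $V:=x/U=NL$. Then \eqref{eq:ranges} holds and $j\geq1$. We cut each word after $a_j$ and define $u$ and $v$ as in Section~\ref{sec:cf}, so that $u_1=K_j$ and $u\in[0,U]^2$. Since $u_1v_1\leq c\leq2u_1v_1$, we have $V/4\leq v_1\leq4V$. From \eqref{eq:cut} we get $M<2a_{j+1}U$, so that $v_2\leq v_1/a_{j+1}\leq8N$. We impose these conditions on $v$ and remove the condition $x/2<c\leq2x$, at the cost of a negligible error.

We now separate the head from the tail. By \eqref{eq:inner} we have $g(c)=g(u\cdot v)$. By Lemma~\ref{lem:factor}, the value $\overline{\chi(X^i\gamma X^{i'})}$ is a sum of $O(1)$ products of a function of the head and a function of the tail. By \eqref{eq:approx}, the exponential is one such product up to an error $O(N^{-2})$. These errors contribute $O(xH/N^2)=O(x)$ in total. The only remaining link between the head and the tail is the second inequality in \eqref{eq:cut}, which says that
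\[
a_{j+1}>b(u):=\left\lfloor\frac{M-u_2}{u_1}\right\rfloor.
\]
Since $b(u)\geq0$ and $a_{j+1}\leq v_1\leq x$, this condition is detected by the integral
\[
\int_0^1e(\theta a_{j+1})\,e(-\theta b(u))\sum_{1\leq h\leq x}e(-\theta h)\,d\theta,
\]
and the sum over $h$ has $L^1$-norm $O(\log x)$.

Since $u$ determines the head and $v$ determines the tail, we are left with bilinear forms of the kind estimated in Proposition~\ref{prop:bilinear}. With $T=x/H$ we have
\[
\frac{U^2}{T}\leq\frac{xH}{N^2}=x^{\frac59}H^{\frac19},\qquad
NT^{\frac13}=x^{\frac59}H^{\frac19},\qquad
N^{\frac32}=x^{\frac13}H^{\frac23}\leq x^{\frac59}H^{\frac19}.
\]
So each form is $O(x^{23/18+\ep}H^{1/18})$. There are $O(\log x)$ ranges, and the proposition follows.
\end{proof}

\begin{remark}
Proposition~\ref{prop:short} improves on the trivial bound $xH$ once $H$ exceeds $x^{5/17}$ by a power of $x$. At $H=x^{2/5}$ it agrees with the spectral bound $x^{3/2+\ep}H^{-1/2}$, and for smaller $H$ it is stronger.
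\end{remark}

\section{Proof of Theorem \ref{thm:main}}

Fix a Schwartz function $\varphi$ such that $\widehat\varphi$ is equal to $1$ on $[-1,1]$ and is supported in $[-2,2]$. In particular $\int\varphi(t)\,dt=1$ and $\int t\varphi(t)\,dt=0$. With ${\bf S}$ as in \eqref{eq:def-S}, define
\[
{\bf S}_H(x):=\int_\R{\bf S}(x+Ht)\varphi(t)\,dt=\sum_{c\geq1}\frac{S(c)}{c}\int_{(c-x)/H}^\infty\varphi(t)\,dt.
\]
The trivial bound for $S(c)$ gives
\begin{equation}\label{eq:finest}
{\bf S}(x)-{\bf S}_H(x)\ll H\qquad\text{for }H\geq1.
\end{equation}

Next we compare consecutive scales. We have
\[
{\bf S}_H(x)-{\bf S}_{2H}(x)=\sum_{c\geq1}\frac{S(c)}{c}\,G\left(\frac{c-x}{H}\right),\qquad G(t):=-\int_{t/2}^t\varphi(y)\,dy.
\]
The function $G$ is a Schwartz function, and $2\pi i\xi\,\widehat G(\xi)=\widehat\varphi(2\xi)-\widehat\varphi(\xi)$ is supported in $\frac12\leq|\xi|\leq2$. Suppose that $1\leq H\leq x^{2/5}$. Replacing $1/c$ by $1/x$ introduces an error $O(H^2/x)=O(1)$, so Proposition~\ref{prop:short} gives
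\begin{equation}\label{eq:middle}
{\bf S}_H(x)-{\bf S}_{2H}(x)\ll x^{\frac5{18}+\ep}H^{\frac1{18}}\leq x^{\frac3{10}+\ep}.
\end{equation}
We sum \eqref{eq:middle} over $H=2^{-i}x^{2/5}$ for $i=1,2,\dots$, stopping when $H\asymp x^{3/10}$, and then we apply \eqref{eq:finest}. This shows that
\begin{equation}\label{eq:reduction}
{\bf S}(x)={\bf S}_{H}(x)+O\left(x^{\frac3{10}+\ep}\right)\qquad\text{for }H=x^{\frac25}.
\end{equation}

It remains to evaluate ${\bf S}_H(x)$ for $H=x^{2/5}$, and here we follow \cite{GS}. Let $\psi_0$ be a smooth function supported in $[\frac12,2]$ and equal to $1$ near $1$, and put
\[
\phi(y):=\frac1H\,\varphi\left(\frac{y-x}{H}\right)\psi_0\left(\frac yx\right),\qquad
\widetilde\phi(s):=\int_0^\infty\phi(y)y^s\,dy.
\]
Up to a negligible error we have
\[
{\bf S}_H(x)=\int_0^\infty{\bf S}(y)\phi(y)\,dy=\frac1{2\pi i}\int_{\re s=2}Z\left(\frac{1+s}{2}\right)\widetilde\phi(s)\,\frac{ds}{s}.
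\]
Integration by parts gives $\widetilde\phi(s)\ll x^{\re s}(1+|s|H/x)^{-2}$ for $0\leq\re s\leq2$. We move the contour to $\re s=\ep$, where $\ep$ is smaller than each of the numbers $2s_j-1$. By Proposition~\ref{prop:GS} the integral over the new line is
\[
\ll x^\ep\int_\R(1+|t|)^{-\frac12}\left(1+\frac{|t|H}{x}\right)^{-2}dt\ll x^\ep\left(\frac xH\right)^{\frac12}=x^{\frac3{10}+\ep}.
\]
The pole at $s=2s_j-1$ has residue $\tau_j\widetilde\phi(2s_j-1)/(2s_j-1)$. For fixed $0<s<1$, the moment conditions on $\varphi$ give
\[
\widetilde\phi(s)=x^s+O(x^{s-2}H^2)=x^s+O(1).
\]
Together with \eqref{eq:reduction}, this proves Theorem~\ref{thm:main}. \qed

\section{Poincar\'e series and the exact formula}

In this section we prove Theorem~\ref{thm:petersson}. The analytic continuation below is due to Selberg \cite{Selberg}. The new ingredient is Theorem~\ref{thm:main}, which identifies the continued value with the sum of a convergent series.

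Write $\tau=t+iy$, and let $\Gamma_\infty$ be the stabilizer of $\infty$ in $\Gamma$. For $\re s>1$ define
\[
P(\tau,s):=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\overline{\chi(\gamma)}\,\frac{|j(\gamma,\tau)|^k}{j(\gamma,\tau)^k}\,(\im\gamma\tau)^s\,e(\widetilde m\gamma\tau).
\]
This function lies in $L^2(\Gamma\backslash\H,\chi,k)$, and it satisfies
\begin{equation}\label{eq:resolvent}
\big(\Delta_k-s(1-s)\big)P(\cdot,s)=4\pi\widetilde m\left(s-\tfrac k2\right)P(\cdot,s+1).
\end{equation}
Let $\lambda_0:=\frac k2(1-\frac k2)$. Then $\Delta_k-\lambda_0=L_k^*L_k$, where $L_k$ is the Maass lowering operator. So the spectrum of $\Delta_k$ lies in $[\lambda_0,\infty)$. Since $k>1$, the $\lambda_0$-eigenspace consists of the functions $y^{k/2}f$ with $f$ a holomorphic cusp form. Let $\Pi$ be the orthogonal projection onto this space.

By \eqref{eq:resolvent}, $P(\cdot,s)$ continues holomorphically to $\re s>\frac k2$. We have $\lambda_0-s(1-s)=(s-\frac k2)(s+\frac k2-1)$. So the spectral theorem shows that, as $s\to\frac k2{}^+$ along the real axis,
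\begin{equation}\label{eq:limit}
P(\cdot,s)\longrightarrow\frac{4\pi\widetilde m}{k-1}\,\Pi\,P\left(\cdot,\tfrac k2+1\right)
=\frac{q\,\Gamma(k-1)}{(4\pi\widetilde m)^{k-1}}\,y^{\frac k2}\sum_f\overline{a_f(m)}\,f
\end{equation}
in $L^2$. The last equality follows by unfolding.

On the other hand, for $\re s>1$ the double coset decomposition gives
\begin{equation}\label{eq:fourier}
\frac1q\int_0^qP(\tau,s)e(-\widetilde nt)\,dt=\delta_{m,n}\,y^se^{-2\pi\widetilde my}+\frac1q\sum_{c\geq1}\frac{S(c)}{c^{2s}}\,\mathcal I_c(s,y),
\end{equation}
where
\[
\mathcal I_c(s,y):=y^s\int_\R\tau^{-k}|\tau|^{k-2s}\,e\left(-\frac{\widetilde m}{c^2\tau}-\widetilde nt\right)dt.
\]
Let $\mathcal I_\infty$ denote the same integral without the term $\widetilde m/(c^2\tau)$. Then $\mathcal I_c=\mathcal I_\infty+O(c^{-2})$, locally uniformly for $\re s>\frac12$ and $y>0$. So the sum over $c$ in \eqref{eq:fourier} equals
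\begin{equation}\label{eq:split}
Z(s)\,\mathcal I_\infty(s,y)+\sum_{c\geq1}\frac{S(c)}{c^{2s}}\big(\mathcal I_c(s,y)-\mathcal I_\infty(s,y)\big),
\end{equation}
where the last series converges absolutely for $\re s>\frac12$. At $s=\frac k2$ we have the classical evaluations (see \cite[\S3.2]{Iwaniec})
\begin{align*}
\mathcal I_\infty\left(\tfrac k2,y\right)&=y^{\frac k2}e^{-2\pi\widetilde ny}\,\frac{(2\pi)^ki^{-k}\,\widetilde n^{k-1}}{\Gamma(k)},\\
\mathcal I_c\left(\tfrac k2,y\right)&=y^{\frac k2}e^{-2\pi\widetilde ny}\,2\pi i^{-k}c^{k-1}\left(\frac{\widetilde n}{\widetilde m}\right)^{\frac{k-1}2}J_{k-1}\left(\frac{4\pi\sqrt{\widetilde m\widetilde n}}{c}\right).
\end{align*}

We insert \eqref{eq:split} into \eqref{eq:fourier} and integrate over $1\leq y\leq2$. The resulting identity continues to $\re s>\frac k2$, and by \eqref{eq:limit} its left side has a limit as $s\to\frac k2{}^+$. Since $\int_1^2\mathcal I_\infty(\frac k2,y)\,dy\neq0$, the function $Z(s)$ has no pole at $\frac k2$. It has no pole to the right of $\frac k2$ either, because $s_j(1-s_j)\geq\lambda_0$. So all of the exponents $2s_j-1$ are less than $k-1$.

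Since $k-1>\frac3{10}$, Theorem~\ref{thm:main} now gives ${\bf S}(x)\ll x^{\vartheta}$ for some $\vartheta<k-1$. By partial summation, the series $\sum S(c)c^{-2s}$ converges to $Z(s)$ in a neighborhood of $s=\frac k2$. We may therefore let $s\to\frac k2{}^+$ and recombine the two parts of \eqref{eq:split}. Comparing with \eqref{eq:limit}, we obtain
\[
\frac{q\,\Gamma(k-1)}{(4\pi\widetilde m)^{k-1}}\sum_f\overline{a_f(m)}\,a_f(n)
=\delta_{m,n}+\frac{2\pi i^{-k}}{q}\left(\frac{\widetilde n}{\widetilde m}\right)^{\frac{k-1}2}\sum_{c\geq1}\frac{S(c)}{c}J_{k-1}\left(\frac{4\pi\sqrt{\widetilde m\widetilde n}}{c}\right).
\]
Multiplication by $(\widetilde m/\widetilde n)^{(k-1)/2}$ gives Theorem~\ref{thm:petersson}. \qed

\section{Kloosterman sums for powers of the $\eta$-multiplier}\label{sec:eta}

We now take $\Gamma=\SL_2(\Z)$ and $k>0$, and we let $\chi_k$ be the multiplier system of $\eta^{2k}$. By Dedekind's transformation law (see \cite[\S2.8]{Iwaniec}), for $c>0$ we have
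\[
\chi_k\left(\mat abcd\right)=e\left(k\left(\frac{a+d}{12c}-s(d,c)-\frac14\right)\right).
\]
Let $m:=\lceil k/12\rceil$, so that $\widetilde m=k/12$. Then, as Vardi \cite{Vardi} observed,
\begin{equation}\label{eq:vardi}
S(m,m+n,c,\chi_k)=e(k/4)\,A_{c,k}(n).
\end{equation}
If $0<k<12$, then any cusp form of weight $k$ with multiplier $\chi_k$, divided by $\eta^{2k}$, is a bounded modular function. So $\eta^{2k}$ spans the space of cusp forms, and \eqref{eq:example} follows from Theorem~\ref{thm:petersson} and \eqref{eq:vardi}.

\begin{proof}[Proof of Theorem \ref{thm:dedekind}]
The number of pairs $(c,d)$ in question is $\gg Hx/\log\log x$. By Weyl's criterion and complex conjugation, it is enough to show that for each fixed $k>0$ there is a $\vartheta>0$ with
\begin{equation}\label{eq:weyl}
\sum_{x<c\leq x+H}A_{c,k}(0)\ll Hx^{1-\vartheta}.
\end{equation}
By \eqref{eq:vardi} and Theorem~\ref{thm:main}, for $x\leq y\leq x+H$ we have
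\[
\sum_{x<c\leq y}\frac{A_{c,k}(0)}{c}\ll\sum_jHx^{2s_j-2}+x^{\frac3{10}+\frac\ep2}.
\]
Since each $s_j$ is less than $1$, the right side is $O(Hx^{-\vartheta})$ for some $\vartheta>0$. Partial summation gives \eqref{eq:weyl}.
\end{proof}

\begin{remark}
Suppose that $0<k<1$ and $m=n=1$. The bottom eigenspace of $\Delta_k$ is spanned by $y^{k/2}\eta^{2k}$, whose first Fourier coefficient is not zero. By the residue formula in \cite[Section~6]{AA}, it contributes a non-zero multiple of $x^{1-k}$ to ${\bf S}(x)$. If $k<\frac1{10}$, it follows that no bound $S(1,1,c,\chi_k)\ll c^{9/10+\ep}$ can hold for all $\ep>0$. More precisely, the best admissible $\beta$ in \eqref{eq:GS} tends to $1$ as $k\to0$, while the exponent in Theorem~\ref{thm:main} remains $\frac3{10}$.
\end{remark}

\end{document}
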